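\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\input cyracc.def
\font\tencyr=wncyr10
\def\sha{\text{\tencyr\cyracc{Sh}}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
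\DeclareMathOperator{\Ker}{Ker}

\begin{document}
\title{The Tate-Shafarevich group for abelian varieties over totally real and CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $A$ be an abelian variety over a number field $L$. Write $g_{A/L}$ for the rank of $A(L)$, and
$$
\sha(A/L)=\Ker\Big(H^1(L,A)\to\prod_v H^1(L_v,A)\Big)
$$
for its Tate-Shafarevich group. If $p$ is a prime, we denote by $t_{A/L,p}$ the $\Z_p$-corank of $\sha(A/L)(p)$, and by $\Sel_p(A/L)\subset H^1(L,A[p])$ the $p$-Selmer group. One expects that $t_{A/L,p}$ is always zero, but a descent based on Minkowski's bound for class numbers only shows that it is at most a power of $p$. For an elliptic curve $E/\Q$ with complex multiplication, Coates, Liang and Sujatha \cite{CLS2}, sharpening \cite{CLS1}, proved that $t_{E/\Q,p}\le(1/2+\epsilon)p-g_{E/\Q}$ at all sufficiently large primes of good ordinary reduction. In this paper we prove a logarithmic bound, which holds in every dimension and over a large class of number fields. CM fields are always taken to be totally imaginary.

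\begin{thm}\label{main}
Let $F$ be a CM field, $F^{ab}$ its maximal abelian extension, and $L$ a number field contained in $F^{ab}$. Let $A/L$ be an abelian variety such that either
\begin{enumerate}
\item[(i)] all torsion points of $A$ are defined over $F^{ab}$, or
\item[(ii)] $A$ is an elliptic curve with a model over $L\cap F$.
\end{enumerate}
Then there is a number $c(A,L)$ such that, for every prime $p$,
\begin{equation}\label{bound}
t_{A/L,p}+g_{A/L}\ \le\ \dim_{\F_p}\Sel_p(A/L)\ \le\ c(A,L)\log p .
\end{equation}
\end{thm}

\noindent Case (i) contains the curves of \cite{CLS2}, now with no condition on the reduction at $p$. It contains every geometrically simple abelian variety with complex multiplication over a totally real or CM field (let $F$ contain the reflex field), and the Jacobians of the Fermat curves. Case (ii) contains every elliptic curve over a totally real or CM field. In both cases one may pass to any finite abelian extension, and Theorem \ref{uniform} makes the dependence on that extension explicit.

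The theorem falls short of a bound independent of $p$, which we have not been able to prove. We also cannot treat arbitrary number fields. For elliptic curves over $\Q$ of Selmer corank at most one, the finiteness of $\sha$ has been announced in \cite{O}. In higher rank, the recent papers \cite{Ba}, \cite{CX} concern individual primes.

\medskip

The proof uses no $L$-values. We make a constituent $V$ of $A[p]$ occur in the adjoint of a reducible representation $\bar\rho$, which belongs to a space of automorphic forms whose dimension is at most a power of $p$. We then show that the multiplicity of $\bar\rho$ in this space is exponentially large in the dimension of the Galois cohomology of $V$. For irreducible $\bar\rho$, the Taylor-Wiles method suggests such an estimate, since an Artinian complete intersection of embedding dimension $r$ has length at least $2^r$. Our $\bar\rho$ is reducible, and we know nothing about the Selmer groups of the other constituents of its adjoint. We therefore move an irreducible lift of $\bar\rho$ in a smooth Taylor-Wiles family until it acquires a large adjoint Selmer group, and estimate the multiplicity at that point.

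Several of our tools are borrowed. Patching by ultraproducts comes from \cite{S2} and \cite{P}, and congruences with supercuspidal types from \cite{S2} and \cite{EP}. We rely on the generalized matrix algebras of \cite{BC}, and on Thorne's vanishing theorem \cite{T}. The link between cup products and the rank of an Eisenstein Hecke algebra appears in \cite{WW}. For other approaches to patching in the residually reducible case, see \cite{P}, \cite{NT}, \cite{DT}.

\section{Multiplicities of reducible systems of Hecke eigenvalues}

We begin by fixing notation. Let $F$ be a CM field, $F^+$ its maximal real subfield, and $c$ a complex conjugation. Let $\cK$ be a finite extension of $\Q_p(\mu_p)$, with integers $\cO$, uniformizer $\varpi$ and residue field $k$. We enlarge $\cK$ whenever convenient. Write $\chi_p$ for the cyclotomic character, $\omega$ for its reduction, and $\rho^\dagger=(\rho^c)^\vee(1)$ for a representation $\rho$ of $G_F$. Let $n$ be even. To a regular algebraic, conjugate self-dual, cuspidal (RACSDC) representation $\Pi$ of $GL_n$ over $F$ is attached a de Rham representation $\rho(\Pi)$, compatible with the local Langlands correspondence at all finite places \cite{Ca}. We normalize it by a Tate twist so that $\rho(\Pi)\simeq\rho(\Pi)^\dagger$.

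In this section we assume that $F/F^+$ is unramified at all finite places, and that $p>n[F:\Q]+1$. Let $G$ be the unitary group in $n$ variables for $F/F^+$ which is compact at infinity and quasi-split at all finite places. An automorphic representation $\sigma$ of $G$ has a base change to $GL_n$, compatible with $\sigma$ at the split places and the unramified places. Hence it has a Galois representation $\rho(\sigma)$ (see \cite[\S3.1]{AT}), which we normalize in the same way.

Let $S$ be a finite set of finite places of $F^+$, all split in $F$, which contains those above $p$. Let $\Gamma\supset\Gamma_F\supset\Gamma_\infty$ be the Galois groups over $F^+$, $F$ and $F(\mu_{p^\infty})$ of the maximal extension of $F$ unramified outside $S$. Put
$$
\kappa=[F:\Q]+\#S+\dim\Hom(\Gamma_F,\F_p).
$$
Let $U=\prod U_v$ be a compact open subgroup of the finite adelic points of $G$, hyperspecial outside $S$, and equal to the pro-$p$ Iwahori subgroup above $p$. Let $\cS(U,k)$ be the space of $k$-valued functions on $G(F^+)\backslash G(\mathbb A_{F^+}^\infty)/U$. A semisimple representation $\bar\rho\simeq\bar\rho^\dagger$ of $\Gamma_F$ on $k^n$ determines a maximal ideal $\fm$ of the algebra of Hecke operators at the split places outside $S$. Define
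$$
h=\dim_k\cS(U,k)_\fm .
$$

Write $\bar\rho=\oplus_i\bar\rho_i$ with the $\bar\rho_i$ absolutely irreducible, and put
$$
\fg=M_n(k),\qquad \fg_{ij}=\Hom(\bar\rho_j,\bar\rho_i),\qquad \fl=\oplus_i\,\fg_{ii},\qquad H=\bar\rho(\Gamma_\infty).
$$
Let $\fs_i$ be the trace zero part of $\fg_{ii}$. Let $Z$ be the subgroup of $\Gamma_F$ consisting of the elements which act by a scalar on every $\bar\rho_i$, and let $z_i$ be the resulting characters of $Z$. We suppose that $k$ contains all eigenvalues of $\bar\rho$, and we call $g\in\Gamma_\infty$ {\it regular} if $\bar\rho(g)$ has $n$ distinct eigenvalues. Our hypotheses are the following.
\begin{enumerate}
\item[(H1)] The $\bar\rho(g)$, for $g$ regular, span $\fl$.
\item[(H2)] $H^1(H,\fg)=0$, and each $\fs_i$ is zero or absolutely irreducible under $H$.
\item[(H3)] The $z_i$ are distinct on $Z\cap\Gamma_\infty$, and $\omega$ is non-trivial on $Z$.
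\end{enumerate}
By (H1), $\fs_i^H=0$, and $\fg_{ij}^H=0$ for $i\ne j$. By (H3), no $z_i/z_j$ equals $\omega$, so that $\fg(1)$ has no trivial constituent. Define $i'$ by $\bar\rho_{i'}\simeq\bar\rho_i^\dagger$.

\begin{thm}\label{mult}
Assume (H1)--(H3), and that $h>0$. Then, for $j\ne i,i'$,
\begin{equation}
\dim H^1(\Gamma_F,\fg_{ij})\le 2\log_2h+O(\kappa).
\end{equation}
\end{thm}

Here, and in the proof which follows, implied constants depend only on $n$. Our first task is to find an irreducible lift of $\bar\rho$. For $v\mid p$, choose a uniformizer $\varpi_v$ and a non-trivial additive character $\psi_v$ of the residue field. Define $\theta:U\to\mu_p$ by
$$
\theta(u)=\prod_{v\mid p}\psi_v\big(u_{v,12}+\dots+u_{v,n-1\,n}+\varpi_v^{-1}u_{v,n1}\big).
$$
Let $\cS(U,\theta)$ be the module of $\cO$-valued functions on $G(F^+)\backslash G(\mathbb A_{F^+}^\infty)$ on which $U$ acts by $\theta$. The next lemma does not use (H1)--(H3).

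\begin{lem}\label{type}
The module $\cM_0=\cS(U,\theta)_\fm$ is free of rank $h$. If $\sigma$ is trivial at infinity and contains $\theta$ above $p$, then its base change is cuspidal and $\rho(\sigma)$ is irreducible. For $w\mid p$, all these $\rho(\sigma)$ have the same Hodge-Tate weights, and become crystalline over one fixed finite extension of $F_w$.
\end{lem}
\begin{proof}
By our bound on $p$, the finite subgroups of $G(F^+)$ have order prime to $p$. As $\theta\equiv1\bmod\varpi$, the reduction of $\cS(U,\theta)$ is therefore $\cS(U,k)$. The irreducible representations of $GL_n(F_w)$ which contain the local component of $\theta$ are simple supercuspidal, and are finite in number up to unramified twist \cite{KL}. The rest follows from local-global compatibility.
\end{proof}

Fix a $\sigma$ which contributes to $\cM_0$. Put $\rho=\rho(\sigma)$, and let $\cE$ be the $\cO$-order in $M_n(\cK)$ spanned by its image. The trace of $\rho$ is invariant under the anti-involution $g^*=\chi_p(g)(cgc)^{-1}$ of the group algebra. Hence $*$ induces an anti-involution of $M_n(\cK)$ which preserves $\cE$. Letting $c$ act by $a\mapsto-a^*$ gives the usual extension of $\ad\rho$ to $\Gamma$.

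\begin{lem}\label{order}
After enlarging $\cK$, we can choose a basis for which $M_n(\cO)$ is stable under $*$, and $\cE$ consists of the block matrices whose $(i,j)$ block is divisible by $\varpi^{a_{ij}}$. Here $a_{ii}=0$, and $a_{ij}=a_{j'i'}>0$ for $i\ne j$, and $*$ carries the $(i,j)$ block to the $(j',i')$ block.
\end{lem}
\begin{proof}
By \cite[Theorem 1.4.4, Lemma 1.8.2]{BC}, $\cE$ has such a description by blocks $\cE_{ij}$, permuted by $*$ as stated, with $a_{ii}=0$ and $a_{ij}+a_{ji}>0$ for $i\ne j$. The integers $b_{ijl}=a_{ij}+a_{jl}-a_{il}\ge0$ are characterized by $\cE_{ij}\cE_{jl}=\varpi^{b_{ijl}}\cE_{il}$, whence $b_{ijl}=b_{l'j'i'}$. Let $s$ be the number of the $\bar\rho_i$. After a ramified extension, the numbers $u_i=\frac1{2s}\sum_l(a_{il}-a_{li})$ are integers. A diagonal change of basis then replaces $a_{ij}$ by
$$
a_{ij}-u_i+u_j=\frac1{2s}\sum_l(b_{ijl}+b_{lij}).
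$$
This is positive for $i\neq j$, because $b_{iji}>0$. It is unchanged by $(i,j)\mapsto(j',i')$, and so $*$ preserves $M_n(\cO)$.
\end{proof}

Thus $\rho$ reduces to the block diagonal representation $\bar\rho$. The algebra $\bar\cE=\cE/\varpi\cE$ has semisimple quotient $\fl$, and the graded $\Gamma$-module attached to its radical filtration is isomorphic to $\fg$. The $\Gamma$-module $\fg$ is the direct sum of the centre $\mathfrak z$ of $\fl$ and of the submodules
$$
\fs_i+\fs_{i'},\qquad \fg_{ij}+\fg_{j'i'}\quad(i\ne j),
$$
which we call the diagonal and the off-diagonal {\it pieces}. For a piece $W$, put $r_W=\dim H^1(\Gamma,W)$, and let $r$ be the largest $r_W$. By Shapiro's lemma, it is enough to prove that $r\le2\log_2h+O(\kappa)$. We may assume that $r\ge\kappa$.

For each piece $W$, choose cocycles representing a basis of $H^1(\Gamma,W)$, and list them all as $x_\nu:\Gamma\to W_\nu$. Let $D=k\oplus\bigoplus_\nu k\delta_\nu$, where all products of the $\delta_\nu$ vanish, and put $x=\sum\delta_\nu x_\nu$. Then $\rho_D=(1+x)\bar\rho$ is a representation of $\Gamma_F$, and
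$$
\cN=\fl\oplus\bigoplus_\nu\delta_\nu W_\nu\ \subset M_n(D)
$$
is a $\Gamma$-module of dimension $O(r)$ under $g\circ a=ga+[x(g),ga]$.

Let $X$ be either $\bar\cE$ or $\cN$, and let $g$ be regular. The eigenprojectors $\bar\pi_1,\dots,\bar\pi_n$ of $\bar\rho(g)$ lift uniquely to idempotents $\pi_a(g)$ which are polynomials in the image of $g$ in $\bar\cE$, respectively $M_n(D)$. They belong to $X$. Indeed, in the second case $\pi_a(g)=\bar\pi_a+[w,\bar\pi_a]$, where $w\in\oplus\,\delta_\nu W_\nu$ is such that $x(g)-w+gw$ is fixed by $g$. For a cocycle $\phi$ with values in $X^\vee(1)$, the number $\phi(g)(\pi_a(g))$ depends only on the class of $\phi$. The following lemma takes the place of the usual adequacy of $\ad\bar\rho$.

\begin{lem}\label{detect}
Let $X$ be $\bar\cE$ or $\cN$, and let $\phi\in H^1(\Gamma_F,X^\vee(1))$. If $\phi(g)(\pi_a(g))=0$ for all regular $g$ and all $a$, then $\phi=0$.
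\end{lem}
\begin{proof}
Let $\Delta$ be the kernel of $\bar\rho$ on $\Gamma_\infty$. Suppose first that $X=\cN$. Put $\cN_1=\oplus\,\delta_\nu W_\nu$, and let $\cN_0$ be the part of this sum which comes from diagonal pieces. We claim that $\phi$ comes from $(\cN/\cN_0)^\vee(1)$.

Let $\phi_1$ be the image of $\phi$ under $\cN^\vee(1)\to\cN_1^\vee(1)$. Both $x$ and $\phi_1$ are $\Gamma_F$-equivariant homomorphisms on $\Delta$. If $\gamma$ is the commutator of $g_1,g_2\in\Delta$, then $\rho_D(\gamma)=1$ and $\phi(\gamma)$ kills $\cN_1$. Comparing the hypothesis for $g$ and for $\gamma g$, we see that $\phi(\gamma)$ kills the eigenprojectors of every regular element. So $\phi(\gamma)=0$ by (H1). By the cocycle relation, this says that
\begin{equation}\label{comm}
\phi_1(g_1)([x(g_2),a])=\phi_1(g_2)([x(g_1),a])\qquad(a\in\fl).
\end{equation}
This identity extends bilinearly to the $k$-span $\mathcal Y$ of $(x,\phi_1)(\Delta)$, which is a $\Gamma_F$-submodule of $\cN_1\oplus\cN_1^\vee(1)$. By (H3), the $\omega$-eigenspace of $Z$ in this direct sum is $\cN_0^\vee(1)$. Hence $(0,\phi_0(g_1))\in\mathcal Y$, where $\phi_0$ is the component of $\phi_1$ in $\cN_0^\vee(1)$. Then \eqref{comm} gives $\phi_0(g_1)([x(g_2),a])=0$.

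Since $\fs_i^H=H^1(H,\fs_i)=0$, restriction to $\Delta$ is injective on $H^1(\Gamma_F,\fs_i)$ and on $H^1(\Gamma_F,\fs_i^\vee(1))$. So the $\fs_i$-components of those $x_\nu$ with $W_\nu\supset\fs_i$ are linearly independent on $\Delta$. By (H2), the $\fs_i$-components of the $x(g_2)$ therefore span the whole $\fs_i$-part of $\cN_0$. Taking $a\in\fs_i$, and using $[\fs_i,\fs_i]=\fs_i$, we find that $\phi_0$ vanishes on $\Delta$. Its class is thus zero, which proves the claim.

It now suffices to prove the lemma with $X$ replaced by $\cA$, where $\cA$ is $\bar\cE$ or $\cN/\cN_0$. In each case $\cA$ is an algebra which receives a homomorphism from $k[\Gamma_F]$. Its semisimple quotient is $\fl$, and its radical has only off-diagonal blocks. A subalgebra which maps onto $\fl$ is the whole of $\cA$ precisely when restriction to it is injective on every ${\rm Ext}^1_{\cA}(\bar\rho_j,\bar\rho_i)$. Now $k[\Gamma_F]$ maps onto $\cA$, by definition in the first case, and by the independence of the $x_\nu$ in the second. Restriction from $\Gamma_F$ to $\Gamma_\infty$ is injective on $H^1(\Gamma_F,\fg_{ij})$ for $i\ne j$. Therefore
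\begin{equation}\label{onto}
k[\Gamma_\infty]\to\cA\quad\text{is surjective.}
\end{equation}

Make $\cA\oplus\cA^\vee$ into an algebra in which the bimodule $\cA^\vee$ has square zero. The map $g\mapsto(g,\phi(g)g)$ is multiplicative on $\Gamma_\infty$; let $\cA'$ be the span of its image. The regular elements already span $\cA'$. Indeed, $\cA'/(\Delta-1)\cA'$ is a quotient of $k[H]$ whose simple modules are the $\bar\rho_i$, and so equals $\fl$ by (H2). The span of the regular elements maps onto $\fl$, and is stable under multiplication by $\Delta$. As $\Delta$ acts through a $p$-group, Nakayama's lemma applies.

For regular $g$ we have $\pi_a(g)\cA\pi_a(g)=k\pi_a(g)$, so that the image of $g$ in $\cA$ is a linear combination of the $\pi_a(g)$. By hypothesis, then, the linear form $(a,\alpha)\mapsto\alpha(1)$ vanishes on the regular elements, and hence on $\cA'$. Applying it to a product, we get $\alpha(b)+\beta(a)=0$ for all $(a,\alpha),(b,\beta)\in\cA'$. By \eqref{onto}, $a=0$ implies $\alpha=0$. Thus $\cA'$ is the graph of a derivation $d:\cA\to\cA^\vee$.

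It follows that $\phi$ agrees on $\Gamma_\infty$ with the cocycle $g\mapsto d(g)g^{-1}$ of $\Gamma_F$, which has values in the untwisted module $\cA^\vee$. Its class on $\Gamma_\infty$ is then fixed by both the twisted and the untwisted action of $\Gamma_F$, and so vanishes because $\omega\ne1$. Finally, the abelian group $\Gamma_F/\Gamma_\infty$ has no cohomology in a finite module without trivial constituents. Hence $\phi=0$.
\end{proof}

As the cohomology groups are finite, we can choose regular elements $g_1,\dots,g_t$ which already suffice in Lemma \ref{detect}, for both modules $X$. For each $m\ge1$, Chebotarev's theorem gives a set $Q_m=\{q_{m,1},\dots,q_{m,t}\}$ of $t$ places of $F^+$ outside $S$, split in $F(\mu_{p^m})$, such that a Frobenius element at $q_{m,u}$ has the same images as $g_u$ in $\bar\cE$ and $M_n(D)$. Let $\Gamma_m$ be the analogue of $\Gamma$ for $S\cup Q_m$.

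Fix a non-principal ultrafilter on the positive integers; ``most $m$'' will refer to it. Let $\cG$ be the ultraproduct of the $\Gamma_m$, and $\cG_F$ the subgroup of index 2 corresponding to $F$. Taking limits gives a homomorphism $\cG\to\Gamma$. Let $\cG_u$ be the ultraproduct of the local Galois groups at the $q_{m,u}$. It contains a Frobenius element $f_u$ and a generator $\tau_u$ of tame inertia. We define $\cG_v$ similarly for $v\in S$.

A function on a power of one of these groups, with values in a finite set, is called {\it admissible} if it is the limit along the ultrafilter of continuous functions. A function with values in a profinite group is admissible if it is so in every finite quotient. A function with values in a $\cK$-vector space is admissible if it is an admissible function to a lattice. All cochains and representations will be admissible. If $X$ is a finite $\cO[\Gamma]$-module, then $H^i(\cG,X)$ is the ultraproduct of the groups $H^i(\Gamma_m,X)$. These have bounded order, so $H^i(\cG,X)$ is isomorphic to $H^i(\Gamma_m,X)$ for most $m$. The same holds locally. In this way the duality theorems and Euler characteristic formulae apply to $\cG$.

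For $X=\bar\cE$ or $\cN$, let $H^1_\pi(X)$ be the space of $y\in H^1(\cG,X)$ such that each $y(\tau_u)$ lies in the $k$-span of the $\pi_a(g_u)$. As $y(\tau_u)$ is fixed by $f_u$, we have $H^1_\pi(\bar\cE)=H^1(\cG,\bar\cE)$.

\begin{lem}\label{pt}
We have $\dim H^1_\pi(X)\le nt+O(\kappa\dim X)$. The map
$$
H^1(\cG,\bar\cE)\to\bigoplus_{v\in S}H^1(\cG_v,\bar\cE)
$$
is surjective, and its kernel $\mathcal T$ has dimension $nt+O(\kappa)$. A class in $H^2(\cG,\bar\cE)$ which is trivial on all $\cG_u$ and $\cG_v$ is zero.
\end{lem}
\begin{proof}
The local condition at $q_{m,u}$ has dimension $n+\dim X^{g_u}$. Its annihilator consists of the unramified classes $\phi$ whose value at Frobenius kills all $\pi_a(g_u)$. By the choice of the $g_u$, the dual Selmer group is zero, whatever conditions are imposed at $S$. All the assertions now follow from the Greenberg-Wiles formula and the Poitou-Tate sequence.
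\end{proof}

Let $b=\dim\mathcal T$, let $B=\cO[[Y_1,\dots,Y_b]]$, and write $\fm_B$ for its maximal ideal and $\mathfrak b=(Y_1,\dots,Y_b)$.

\begin{prop}\label{family}
There is a representation $\rho_B:\cG_F\to(\cE\otimes B)^\times$, congruent to $\rho$ modulo $\mathfrak b$, with $\rho_B(g^*)=\rho_B(g)^*$. It is conjugate to $\rho$ on each $\cG_v$, and it identifies the tangent space of $B/\varpi$ with $\mathcal T$. On $\cG_u$ it has the form $\sum_a\chi_{u,a}\pi_{u,a}$, where the $\chi_{u,a}$ are characters and the $\pi_{u,a}$ are the eigenprojectors of $\rho_B(f_u)$.
\end{prop}
\begin{proof}
Put $\mathcal U_i=1+\cE\otimes\fm_B^i\mathfrak b$. Let $\cG_F$ act on $\mathcal U_0$ by conjugation through $\rho$, and let $c$ act by $a\mapsto(a^*)^{-1}$. Then $\mathcal U_i/\mathcal U_{i+1}$ is a sum of copies of $\bar\cE$, and is central in $\mathcal U_0/\mathcal U_{i+1}$. We construct a cocycle $\beta:\cG\to\mathcal U_0$, trivial in cohomology on each $\cG_v$, by successive approximation. Modulo $\mathcal U_1$, take $1+\sum Y_i\lambda_i$, where the $\lambda_i$ represent a basis of $\mathcal T$.

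Suppose $\beta$ is defined modulo $\mathcal U_i$. The obstruction to lifting it is trivial on $\cG_v$. On $\cG_u$, the homomorphism $\beta\rho$ maps inertia to a finite $p$-group. Since the norm of $q_{m,u}$ is $1$ modulo $p^m$, its image is abelian. The commutant of the image of $f_u$ is spanned by its $n$ eigenprojectors, and so $\beta\rho$ has the form $\sum\chi_{u,a}\pi_{u,a}$. The idempotents lift. So do the characters, because the admissible characters of $\cG_u$ with values in a finite abelian $p$-group are those of $\Z_p^2$. Hence the obstruction is trivial on $\cG_u$ too. By Lemma \ref{pt}, a lift exists, and it can be altered so as to be a coboundary on every $\cG_v$.

We pass to the limit; the local trivializations pass to the limit by compactness. As $p$ is odd, we may change $\beta$ by a coboundary so that $\beta(c)=1$. Then $\rho_B=\beta\rho$ has the stated properties.
\end{proof}

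We let $\cG$ act on $M_n(B)$ through $\ad\rho_B$, with $c$ acting by $-*$. For a 1-cochain $y$, define
\begin{equation}\label{partial}
\partial y=\big(\tr(\pi_{u,a}\,y(\tau_u))\big)_{u,a}\in B^{nt}.
\end{equation}
This vanishes on coboundaries. We use the same notation for all specializations of $\rho_B$.

\begin{prop}\label{point}
After enlarging $\cK$, there is a specialization $\rho'$ of $\rho_B$ over $\cO$ which is absolutely irreducible, and for which
\begin{equation}\label{rank}
\dim_\cK\partial\big(H^1(\cG,\ad\rho'\otimes\cK)\big)\le nt-r+O(\sqrt{\kappa r}).
\end{equation}
\end{prop}
\begin{proof}
By Nakayama's lemma, the image of every specialization $\rho'$ spans $\cE$, so $\rho'$ is absolutely irreducible. Moreover $\cE$ is a stable lattice in $\ad\rho'\otimes\cK$, with reduction $\bar\cE$. By Lemma \ref{pt}, the cohomology group in \eqref{rank} has dimension at most $nt+O(\kappa)$. We must therefore find a $\rho'$ for which the kernel of $\partial$ on it has dimension at least $r-O(\sqrt{\kappa r})$.

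\medskip

We first express this kernel by a matrix. Let $C$ be the mapping fibre of $\partial:C^\bullet(\cG,M_n(B))\to B^{nt}[-1]$. After any specialization, its $H^1$ is the kernel of $\partial$ on cohomology. The terms of $C$ are completions of free $B$-modules, and $C\otimes k$ has finite cohomology, concentrated in degrees $0,1,2$. Splitting off a contractible summand, we obtain a complex $P^0\to P^1\to P^2$ of finite free $B$-modules whose differentials vanish modulo $\fm_B$. It is unique up to isomorphism. Localization gives a map
$$
P^2\to H^2(C)\to\bigoplus_uH^2(\cG_u,M_n(B))\simeq B^{nt},
$$
which is surjective by Poitou-Tate duality, because $\fg(1)$ has no invariants. Let $P'$ be its kernel, and let $J$ be the matrix of $P^1\to P'$. As $P^0$ has rank at most $n^2$, it is enough to make the kernel of $J$ large.

Modulo $\varpi$, the representation $\rho_B$ is block diagonal, and the whole construction decomposes according to $\fg=\mathfrak z\oplus\bigoplus W$. We may thus choose bases in which $J$ is block diagonal modulo $\varpi$, with blocks $J_{\mathfrak z}$ and $J_W$. A class in $H^1(\cG,W)$ is killed by $\partial$ exactly when it comes from $\Gamma$, so $J_W$ has $r_W$ columns. In the Euler characteristic, the contribution of the target of $\partial$ cancels that of the local groups $H^2$. Since the global Euler characteristic of $W$ is at most zero, $J_W$ has at most $r_W$ rows. Likewise $J_{\mathfrak z}$ has at most $n\kappa$ rows. By adding zero rows to $J$, we make every $J_W$ square.

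\medskip

We next show that the linear parts of the $\sum r_W^2$ entries of the $J_W$ are almost independent. Let $\lambda\in\mathcal T$ be a tangent vector at which they all vanish, and let $\bar\lambda$ be the induced cocycle with values in $\fl$. Then each $x_\nu$ lifts to a cocycle $x_\nu+\epsilon y_\nu$, killed by $\partial$, with values in $W_\nu\otimes k[\epsilon]$. Here $\epsilon^2=0$, and the action is twisted by $1+\epsilon\bar\lambda$. With $y=\sum\delta_\nu y_\nu$, this means that
$$
y(gg')=y(g)+gy(g')+[\bar\lambda(g),gx(g')],\qquad\tr(\bar\pi_{u,a}\,y(\tau_u))=0 .
$$
The first equation shows that $\tilde\lambda(g)=\bar\lambda(g)+y(g)+[x(g),\bar\lambda(g)]$ is a cocycle with values in $\cN$. The element $\tilde\lambda(\tau_u)$ commutes with $\rho_D(g_u)$, and so is a $D$-linear combination of the $\pi_a(g_u)=\bar\pi_{u,a}+[w,\bar\pi_{u,a}]$. Its coefficients are the traces $\tr(\pi_a(g_u)\tilde\lambda(\tau_u))$. They lie in $k$ by the second equation, since $x(\tau_u)=0$ and $\bar\lambda(\tau_u)$ commutes with $\bar\pi_{u,a}$. Hence $\bar\lambda$ lies in the image of
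\begin{equation}\label{proj}
H^1_\pi(\cN)\to H^1(\cG,\fl).
\end{equation}

The kernel of \eqref{proj} contains the image of $\oplus_\nu H^1(\Gamma,W_\nu)$, which has dimension at least $\sum r_W^2-n$. So, by Lemma \ref{pt}, the image of \eqref{proj} has dimension at most $nt-\sum r_W^2+O(\kappa r)$. Also, if the class of $\bar\lambda$ is zero, then every $\lambda(\tau_u)$ is zero, and $\lambda$ lies in $H^1(\Gamma,\bar\cE)$, which has dimension $O(r)$. As $\dim\mathcal T=nt+O(\kappa)$, we conclude that the space $\mathcal R\subset\oplus_WM_{r_W}(k)$ of linear relations between the linear parts has dimension
$$
\mu=O(\kappa r).
$$

Let $\prod_W(GL_{r_W}\times GL_{r_W})$ act by row and column operations. By Borel's fixed point theorem, the closure of the orbit of $\mathcal R$ in the Grassmannian contains a subspace fixed by the standard Borel subgroup. This subspace is spanned by matrix units. If it contains the unit $(i,j)$ of some block, it contains all units $(i_1,j_1)$ of that block with $i_1\le i$ and $j_1\le j$, so that $ij\le\mu$. It therefore meets trivially the span of the units with $i,j>\sqrt\mu$. This is an open condition. So, after enlarging $k$ and changing bases, we may assume that it holds for $\mathcal R$.

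\medskip

Now discard the rows and columns of $J$ which belong to $\mathfrak z$, and those of index at most $\sqrt\mu$ in each piece. In all we discard $O(\sqrt{\kappa r})$ rows. Write what remains as
$$
J'=\begin{pmatrix}J_{00}&J_{01}\\J_{10}&J_{11}\end{pmatrix},
$$
where $J_{00}$ belongs to a piece with $r_W=r$. The entries of $J_{00}$ and of the diagonal blocks of $J_{11}$ are independent in $\fm_B/(\varpi,\fm_B^2)$. They are thus part of a system of coordinates for $B$ over $\cO$. All other entries of $J'$ are divisible by $\varpi$.

Adjoin a square root $\varpi'$ of $\varpi$. Specialize the diagonal blocks of $J_{11}$ to $\varpi'$ times the identity, and specialize to zero the remaining coordinates, apart from the entries of $J_{00}$. Then $J_{11}$ is $\varpi'$ times an invertible matrix, and
$$
J_{00}-J_{01}J_{11}^{-1}J_{10}\equiv J_{00}\bmod\varpi'.
$$
The entries of the left hand side are therefore again coordinates, and we specialize them to zero. At the resulting point, the dimension of the kernel of $J'$ is the size of $J_{00}$, which is at least $r-\sqrt\mu$. Restoring the discarded rows, we see that the kernel of $J$ has dimension at least $r-O(\sqrt{\kappa r})$.
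\end{proof}

We now bring in the automorphic forms. Order the eigenvalues of each $\bar\rho(g_u)$, and let $\Delta_m$ be the maximal $p$-quotient of $\prod_{q\in Q_m}(\F_q^\times)^n$, where $\F_q$ is the residue field at $q$. The Taylor-Wiles construction gives a module $\cM_m$ of forms of type $\theta$, with level raised at $Q_m$, which has the following properties (see \cite[\S5]{KT} and \cite[\S\S3--4]{NT}). It is free over $\cO[\Delta_m]$, and its coinvariants are isomorphic to $\cM_0$, compatibly with the Hecke operators. For each $\sigma$ which contributes to $\cM_m$, the restriction of $\rho(\sigma)$ at $q\in Q_m$ is a sum of $n$ characters, which give the action of $\Delta_m$ through class field theory. The irreducibility of $\bar\rho$ plays no role here. One uses only that $G(F^+)$ has no $p$-torsion, that $q$ splits in $F(\mu_p)$, and that the Frobenius eigenvalues of $\bar\rho$ at $q$ are distinct.

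Let $\Lambda=\cO[[s_{u,a}]]$, in $nt$ variables. It acts on $\cM_m$ through $\cO[\Delta_m]$, with $1+s_{u,a}$ acting as the value of the $a$-th character on the chosen generator of tame inertia at $q_{m,u}$. Let $\T_m$ be the $\Lambda$-algebra of Hecke operators on $\cM_m$, and let $T_m$ be the $\T_m$-valued pseudocharacter given by the traces of the $\rho(\sigma)$. Choose bases of the $\cM_m$ which lift a basis of $\cM_0$. Passing to the limit along the ultrafilter, we obtain an admissible function
$$
T:\cG_F\to M_h(\Lambda).
$$
Let $\T$ be the $\Lambda$-algebra generated by its values. It is commutative and finite over $\Lambda$, and $T$ is a $*$-invariant pseudocharacter of dimension $n$.

We use the theorem of Nyssen and Rouquier: a pseudocharacter over an Artinian local ring, whose reduction is the trace of an absolutely irreducible representation, is the trace of a representation, unique up to conjugacy. The matrix entries of this representation are linear combinations of translates of the trace, so it is admissible if the trace is.

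\begin{lem}\label{dr}
Let $R$ be an Artinian local quotient of $\T[1/p]$ with residue field $\cK$, over which $T$ is the trace of a residually absolutely irreducible representation $\rho_R$. Then $\rho_R$ is de Rham at each $w\mid p$, and
\begin{equation}\label{tame}
\rho_R(\tau_u)=\sum_a(1+s_{u,a})\pi_{u,a},
\end{equation}
where the $\pi_{u,a}$ are the eigenprojectors of $\rho_R(f_u)$.
\end{lem}
\begin{proof}
By Hensel's lemma, the eigenprojectors at level $m$ are polynomials in Frobenius with coefficients in $\T_m$. The identity $T_m\big((\tau_u-\sum_a(1+s_{u,a})\pi_{u,a})g\big)=0$ holds for all $g$, and passes to the limit. This gives \eqref{tame}, because the trace form is non-degenerate.

Let $R_0$ be the image of $\T$ in $R$, and $\cL$ the $R_0$-span of $\rho_R(\cG_F)$. By the non-degeneracy again, $\cL$ is a lattice in $M_n(R)$, and the sublattices
$$
\cL_i=\{a\in\cL:\tr(a\cL)\subset p^iR_0\}
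$$
are cofinal with the $p^i\cL$. The finite module $\cL/\cL_i$ is the module spanned by the translates of the function $T\bmod p^iR_0$. For most $m$, the ring $R_0/p^i$ is a quotient of $\T_m$, and $\cL/\cL_i$ is the ultraproduct of the modules spanned by the translates of the images of the $T_m$. As $G_{F_w}$ is topologically finitely generated, $\cL/\cL_i$ is isomorphic to one of these as a $G_{F_w}$-module. It is thus a quotient of the span of the translates of $T_m$ itself, which is a lattice in a sum of representations $\rho(\sigma)$.

Liu \cite{L} has proved that a lattice is semistable if all its finite quotients are subquotients of lattices in semistable representations with Hodge-Tate weights in a fixed interval. In view of Lemma \ref{type}, $\cL$ is potentially semistable, and hence so is $\rho_R$.
\end{proof}

Make $B$ a $\Lambda$-algebra by $1+s_{u,a}\mapsto\chi_{u,a}(\tau_u)$. Then $\rho_B$ also satisfies \eqref{tame}.

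\begin{prop}\label{modular}
There is a homomorphism of $\Lambda$-algebras $\T\to B$ which sends $T$ to $\tr\rho_B$.
\end{prop}
\begin{proof}
Thorne's theorem \cite{T} states that $H^1_f(F^+,\ad\rho)=0$ if $\rho$ is attached to a RACSDC representation and is irreducible over $F(\mu_{p^\infty})$. This applies to our $\rho$, by Lemma \ref{type} and \eqref{onto}. As the local components of a cuspidal representation are generic, the local group $H^1_f$ is all of $H^1$ away from $p$, and is $H^1_g$ above $p$ (see \cite[\S1]{Al}). So a deformation of $\rho$ over $\cK[\epsilon]$ is trivial if it has $*$-invariant trace, is de Rham above $p$, and kills every $\tau_u$.

Let $\hat\Lambda$, $\hat\T$ and $\hat B$ be the completions of $\Lambda[1/p]$, $\T[1/p]$ and $B[1/p]$ at the points given by $\rho$. For $i\ge1$, let $R_i$ be the $\hat\Lambda$-subalgebra of
$$
\hat\T/\fm_{\hat\T}^i\times\hat B/\fm_{\hat B}^i
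$$
generated by the pairs $(T(g),\tr\rho_B(g))$. It is local, and it carries a deformation of $\rho$ with $*$-invariant trace. This deformation embeds in the sum of the deformations over the two factors. It is therefore de Rham and satisfies \eqref{tame}, by Lemma \ref{dr} and Proposition \ref{family}. By the first paragraph, no homomorphism of $R_i$ onto $\cK[\epsilon]$ kills all the $s_{u,a}$. Hence $\hat\Lambda\to R_i$ is surjective.

In particular $\hat\Lambda\to\hat\T$ is surjective. It is injective because $\hat\T$ acts on a non-zero direct summand of $\hat\Lambda^h$. The surjectivity onto every $R_i$ now shows that the composite $\T\to\hat\T\simeq\hat\Lambda\to\hat B$ sends $T$ to $\tr\rho_B$. Its image therefore lies in $B$.
\end{proof}

It remains to deduce Theorem \ref{mult}. By Proposition \ref{modular}, the representation $\rho'$ of Proposition \ref{point} defines a point of $\T$. Let $\T'$ and $\Lambda'$ be the completions of $\T[1/p]$ and $\Lambda[1/p]$ at this point, and let $\fm'$ be the maximal ideal of $\T'$. Then $\Lambda'$ is regular of dimension $nt$, and $\T'$ acts faithfully on a non-zero direct summand $\cM'$ of $\Lambda'^h$.

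A tangent vector of $\T'$ gives a deformation of $\rho'$ with $*$-invariant trace, and thus a class $y\in H^1(\cG,\ad\rho'\otimes\cK)$. By \eqref{partial} and \eqref{tame}, the coordinates of $\partial y$ are the derivatives of the $\log(1+s_{u,a})$ along this vector. So, by \eqref{rank}, the map from the tangent space of $\T'$ to that of $\Lambda'$ has a cokernel of dimension $r'\ge r-O(\sqrt{\kappa r})$. In other words, $\Lambda'$ has a regular system of parameters of which $r'$ members lie in $\fm'^2$. Let $\mathfrak q$ be the ideal of $\T'$ generated by this system. The standard inequality for the multiplicity of a system of parameters \cite[Theorem 14.9]{M} gives
$$
h\ \ge\ {\rm rank}_{\Lambda'}\cM'\ =\ e(\mathfrak q,\cM')\ \ge\ 2^{r'}e(\fm',\cM')\ \ge\ 2^{r'}.
$$
Hence $r\le\log_2h+O(\sqrt{\kappa r})\le\log_2h+r/2+O(\kappa)$, and Theorem \ref{mult} follows. \qed

\section{Congruences with Eisenstein series}

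In this section we place a given representation $V$ inside the adjoint of a suitable $\bar\rho$, and bound $h$ by the mass formula. We now let $F$ be a CM field which properly contains an imaginary quadratic field, and write $d_F$ for the absolute value of its discriminant. The symbols $c_1,c_2,\dots$ stand for positive numbers depending only on $F$. For an integer $N$, let $G_{F,N}$ be the Galois group of the maximal extension of $F$ unramified outside $N$.

We call an irreducible representation of $G_{F,Np}$ over $\bar\F_p$ {\it automorphic} if it is attached to a regular algebraic cuspidal representation of a general linear group over $F$, unramified outside $Np$. Every character is automorphic. The property is preserved by duality, and by twisting with characters of $G_{F,Np}$.

\begin{thm}\label{coh}
Let $p>64[F:\Q]+1$. Let $V$ be a representation of $G_{F,Np}$ over $\bar\F_p$, whose Artin conductor away from $p$ divides the positive integer $N$. Assume that either
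\begin{enumerate}
\item[(a)] $V$ is a character whose square is not a power of $\omega$, or
\item[(b)] $V$ is automorphic of dimension 2, and its image lies between $SL_2(\F_p)$ and $\bar\F_p^\times GL_2(\F_p)$.
\end{enumerate}
Then $\dim H^1(G_{F,Np},V)\le c_1\log(Np)$.
\end{thm}

Let $\ell$ be the least prime which is $1$ modulo $37$ and does not divide $Npd_F$. Let $\xi$ be a character of $G_\Q$ of order $37$ and conductor $\ell$, with values in $\bar\F_p^\times$. Put
$$
\bar\rho=\eta\oplus\eta^\dagger,\qquad\eta=\begin{cases}V\xi\oplus\xi&\text{in case (a),}\\ V\xi\oplus\xi\oplus\xi^2&\text{in case (b).}\end{cases}
$$
Thus $n$ is 4 or 8, and $V=\Hom(\xi,V\xi)$ is one of the modules $\fg_{ij}$ with $j\ne i,i'$.

Put $M=Np\ell d_F$. Let $\ell_1,\ell_2$ be the two least primes which are $1$ modulo $4$ and do not divide $M(8M-1)$, and define
$$
F_0=F(\sqrt{1-8M}),\qquad F_1=F_0(\sqrt{\ell_1}),\qquad F_2=F_1(\sqrt{\ell_2}).
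$$
Every place above $M$ splits in $F_i/F_i^+$. As $F/F^+$ is unramified outside $M$, the extensions $F_i/F_i^+$ are unramified at all finite places. By the prime number theorem for arithmetic progressions, $M$ and the $d_{F_i}$ are at most $(Np)^{c_2}$. We shall apply Theorem \ref{mult} over the field $F'$, equal to $F_1$ in case (a) and to $F_2$ in case (b), with $S$ the set of places above $M$.

\begin{lem}\label{hyp}
The restriction of $\bar\rho$ to $F'$ satisfies (H1)--(H3).
\end{lem}
\begin{proof}
Every non-trivial subextension of $F'/F$ is ramified at a prime not dividing $M$, so we may check the hypotheses over $F$. Group the constituents of $\bar\rho$ into the clusters $(V\oplus1)\xi$, $(V\oplus1)^\dagger\xi^{-1}$ and, in case (b), $\xi^2$ and $\xi^{-2}\omega$. Inertia at $\ell$ lies in $Z\cap\Gamma_\infty$. It acts on these clusters by $\zeta,\zeta^{-1},\zeta^2,\zeta^{-2}$, where $\zeta$ runs over $\mu_{37}$.

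Let $\Omega$ be the set of $g\in\Gamma_\infty$ for which each of $V(g)\oplus1$ and $V^\dagger(g)\oplus1$ has distinct eigenvalues. If we multiply $g\in\Omega$ by inertia at $\ell$, the product is regular for all but at most $\binom82=28$ values of $\zeta$. By Vandermonde's determinant, the span of the regular elements contains the component of $\bar\rho(g)$ in each cluster. By symmetry, (H1) will follow once we know that $\Omega$ spans $\End(V)\times k$.

In case (a), $V$ and $V^\dagger$ have the same order $e\ge3$ on $\Gamma_\infty$. Thus $\Omega$ has measure greater than $1-2/e\ge1/e$, and $V$ is not constant on it. This proves (H1). The group $H$ has order prime to $p$ and $Z=\Gamma_F$, so (H2) and (H3) are clear.

In case (b), let $P$ be the last term of the derived series of $\bar\rho(\Gamma_F)$. It is contained in $H$. It is a perfect subgroup of $SL_2(\F_p)^2$ which maps onto both factors. By Goursat's lemma, it is the whole product or the graph of conjugation by an element of $GL_2(\F_p)$. In either case $P\bar\rho(Z)$ has index at most 4 in $\bar\rho(\Gamma_F)$. Every matrix in $SL_2(\F_p)$ with trace different from $\pm2$ lies in $V(\Omega)$. These matrices span $\End(V)$, and their set is stable under $-1$. This gives (H1).

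Under $P$, the module $\fg$ is a sum of modules ${\rm Sym}^a$, or of external tensor products of two such, with $a\le2$. We have $H^1(SL_2(\F_p),{\rm Sym}^a)=0$ for $a\le 2$ and $p\ge7$. Since $P$ has index prime to $p$, (H2) follows. For (H3), inertia at $\ell$ separates different clusters, and $(-1,-1)\in P$ separates the constituents within a cluster. Lastly, $\omega$ has order greater than 4, and so is non-trivial on $Z$.
\end{proof}

To show that $\bar\rho$ occurs on the definite unitary group, we quote two results.

\medskip

(A) Let $V'$ be an automorphic representation of $G_{F,M}$ of dimension $d$. By Scholze's theorem \cite[Theorem IV.3.1 and \S V.2]{S1}, the system of Hecke eigenvalues attached to $V'\oplus V'^\dagger$ is the reduction of that of a holomorphic cusp form on the quasi-split group $U(d,d)$, unramified outside $M$, and of arbitrarily large scalar weight. By \cite{Sh} (see also \cite[Theorem 2.3.3]{ACC}), this form has a regular algebraic base change $\Pi(V')$, unramified outside $M$, which is an isobaric sum of conjugate self-dual discrete representations. The entries of its infinitesimal character tend to infinity in absolute value with the weight.

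\medskip

(B) Let $K$ be a CM field, unramified over $K^+$ at all finite places. Let $\Pi_1,\Pi_2$ be RACSDC representations of $GL_{2d}$ over $K$, unramified at the inert places, with $\Pi_1\boxplus\Pi_2$ regular algebraic. Let $K'$ be the compositum of $K$ with a totally real quadratic extension of $K^+$, over which both remain cuspidal. Then $(\Pi_1\boxplus\Pi_2)_{K'}$ is the base change of an automorphic representation $\sigma$ of the group $G$ of \S2 for $K'$ and $n=4d$, and $\sigma$ is unramified at the inert places. This is the descent theorem of \cite[\S3.1]{AT}, with the set $\Sigma$ there taken to be empty. It is also a case of the multiplicity formula \cite[Theorem 1.7.1]{KMSW}, in which the signs at the infinite places cancel in pairs.

\begin{lem}\label{count}
There is a subgroup $U$ as in \S2, over $F'$, for which $0<h\le(Np)^{c_3}$.
\end{lem}
\begin{proof}
Let $V'$ be one of $V\xi$, $\xi$, $\xi^2$. Looking at inertia at $\ell$, we see that $V'^\dagger$ is not a twist of $V'$ by a power of $\omega$. Hence $\Pi(V')$ has a single discrete summand, and this summand is not residual. So $\Pi(V')$ is cuspidal. It remains so over each $F_i$, because each step of the tower is ramified at a place where $\Pi(V')$ is not.

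In case (a), take $\Pi(V\xi)$ of much larger weight than $\Pi(\xi)$, and apply (B) to $F_1/F_0$. We obtain a $\sigma$, unramified outside $S$, for which $\rho(\sigma)$ lifts $\bar\rho$. Let $v\in S$ be prime to $p$. Then $\sigma_v$ is generic. Swan conductors are unchanged by reduction modulo $p$, so its conductor exponent is at most $n$ plus the Swan exponent of $\bar\rho$. Take for $U_v$ the congruence subgroup which fixes the new vector. Outside $S$, take hyperspecial subgroups under which $\sigma$ has a fixed vector.

A sufficiently small open normal subgroup $U'_p$ of $U_p=\prod_{v\mid p}U_v$ fixes a vector of $\sigma$, and acts trivially on the reduction of its coefficient system. Thus $\cS(U^pU'_p,k)_\fm\ne0$. Taking invariants under the $p$-group $U_p/U'_p$ gives $h>0$.

In case (b), we first carry out the same argument with $\xi$ and $\xi^2$. Lemma \ref{type} then gives a RACSDC representation $\Pi_2$ of $GL_4$ over $F_1$, unramified outside $M$, whose Galois representation lifts $\xi\oplus\xi^2\oplus\xi^\dagger\oplus(\xi^2)^\dagger$. We now apply (B) to $F_2/F_1$, with $\Pi_1=\Pi(V\xi)$ of large weight, and conclude as before that $h>0$.

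In both cases $U$ has index at most $M^{c_4}$ in a subgroup which is hyperspecial everywhere. By \cite{GHY}, the mass of the latter is
$$
2^{1-n[F'^+:\Q]}\prod_{i=1}^n|L(1-i,\delta^i)|,
$$
where $\delta$ is the quadratic character of $F'/F'^+$. By the functional equation, this is at most $d_{F'}^{c_5}$. The finite subgroups of $G(F'^+)$ have bounded order, since $n[F':\Q]\le64[F:\Q]$. The upper bound for $h$ follows.
\end{proof}

By class field theory and Minkowski's bound for the class number of $F'$, we have $\kappa\le c_6\log(Np)$. As $[F':F]$ is prime to $p$, the group $H^1(G_{F,Np},V)$ injects into $H^1(G_{F',M},V)$. Theorem \ref{coh} is now a consequence of Theorem \ref{mult} and Lemmas \ref{hyp} and \ref{count}. \qed

\section{Application to the Tate-Shafarevich group}

Let $A$, $L$ and $F$ be as in Theorem \ref{main}. Restriction to a finite extension is injective on $\Sel_p$ whenever $p$ does not divide the degree. So, for large $p$, we may replace $L$ by $LF$. We prove a statement which is uniform in abelian extensions.

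\begin{thm}\label{uniform}
Assume that $L\supset F$. There is a number $C$, depending only on $A$, $L$ and $F$, with the following property. If $p\ge C$, and $L'$ is a finite abelian extension of $F$ which contains $L$ and whose conductor $\mathfrak f$ is prime to $p$, then
$$
\dim_{\F_p}\Sel_p(A/L')\le C\,[L':F]\log(p\,{\rm N}\mathfrak f).
$$
\end{thm}
\begin{proof}
By the remark just made, we may replace $F$ by any fixed CM extension, and $L,L'$ by their composita with it. So we assume that $F$ properly contains an imaginary quadratic field. If $A$ is an elliptic curve with complex multiplication as in (ii), we adjoin the field of complex multiplication to $F$, and we are then in case (i).

Let $N$ be divisible by $\mathfrak f$ and by the primes of bad reduction of $A$. Then
$$
\Sel_p(A/L')\subset H^1(G_{L',Np},A[p])=H^1(G_{F,Np},{\rm Ind}_{L'}^FA[p]).
$$
Over $\bar\F_p$, the induced module has at most $2[L':F]\dim A$ irreducible constituents $V$. It suffices to check that Theorem \ref{coh} applies to each of them, with $N$ a fixed multiple of $({\rm N}\mathfrak f)^2$.

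In case (i), $V$ is a character of the abelian extension $L'(A[p])/F$. Its restriction to $G_{L'}$ is a constituent of $A[p]\otimes\bar\F_p$. By Faltings' theorem, $A$ has complex multiplication over $L$. By \cite{ST}, it has good reduction everywhere over $L(A[15])$. Hence, away from $p$, the conductor of $V$ divides the product of $\mathfrak f$ with the conductor of $L(A[15])/F$.

The Tate modules of $A$ over $L'$ are given by algebraic Hecke characters whose infinity types $\sum a_\iota\iota$ have all $a_\iota\in\{0,1\}$, with both values occurring \cite[\S7]{ST}. For large $p$, the prime $p$ is unramified in $L'$, and $A$ has good reduction above it. On the local units at a place of $L'$ above $p$, the character $V$ is then $\prod\bar\iota^{\,-a_\iota}$, and $\omega$ is $\prod\bar\iota^{\,-1}$, where $\bar\iota$ runs over the embeddings of the residue field. Suppose that $V^2=\omega^i$, with $0\le i\le p-2$. The uniqueness of expansions in base $p$ would give $2a_\iota=i$ for every $\iota$, which is impossible. Thus (a) holds.

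There remains the case of an elliptic curve over $F$ without complex multiplication. By \cite[\S7.1]{ACC}, it is attached to a regular algebraic cuspidal representation of $GL_2$ over some finite CM extension, which we may take to be $F$ itself. By Serre's theorem \cite{Se}, the image of $G_F$ on $A[p]$ contains $SL_2(\F_p)$ for large $p$. Each $V$ is a twist of $A[p]$ by a character of conductor dividing $\mathfrak f$, and so (b) holds.
\end{proof}

Taking $L'=L$, we obtain the second inequality of \eqref{bound} for all large $p$. The finitely many other primes are absorbed into $c(A,L)$, since $\Sel_p(A/L)$ is finite. The first inequality follows from the exact sequence
$$
0\to A(L)/pA(L)\to\Sel_p(A/L)\to\sha(A/L)[p]\to0 .
$$
Theorem \ref{main} is proved. \qed

\end{document}
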